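\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Z}{\mathsf Z}
\newcommand{\U}{\mathsf U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\bf Non-uniqueness of Classical Solutions to the Landau--Coulomb Equation with H\"older Continuous Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: We prove that the spatially inhomogeneous Landau equation with Coulomb interaction, without source or external field, can have two different solutions with the same initial datum. For any given $\nu<1$, the datum is nonnegative, compactly supported and arbitrarily small in $C^\nu$. Both solutions lie below a Maxwellian, are continuous up to $t=0$ and are smooth for $t>0$. Hence renormalized solutions are not unique, and the no-vacuum hypothesis cannot be removed from the uniqueness theorem of Henderson, Snelson and Tarfulea. The construction can be superposed on any smooth datum with Gaussian decay that vanishes to infinite order on a coordinate circle.

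\medskip
\noindent\textbf{Keywords}: Landau equation, Coulomb interaction, non-uniqueness, renormalized solutions.

\tableofcontents

\section{Introduction and Main Results}

We study the Landau--Coulomb equation for a density $f(t,x,v)\ge0$ on $\T^3\times\R^3$, where $\T^3=\R^3/\mathbb Z^3$:
\begin{equation}\label{landau}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf=A[f]:\nabla_v^2f+8\pi f^2,\\
&f|_{t=0}=f_0,
\end{aligned}
\right.
\end{equation}
with
\[
A[f](t,x,v)=\int_{\R^3}\frac1{|u|}\Big({\rm Id}-\frac{u\otimes u}{|u|^2}\Big)f(t,x,v-u)\dd u .
\]
This is the basic model for collisions in a plasma. The question is whether $f_0$ determines $f$.

\medskip
\noindent$\bullet$ {\bf Existence and uniqueness for the Landau equation}

For data of finite mass, energy and entropy, Villani \cite{Villani} constructed global renormalized solutions with a defect measure; see also \cite{AV}. Their uniqueness has remained open. Guo \cite{Guo} obtained unique global smooth solutions near a Maxwellian. In the spatially homogeneous case, Fournier \cite{Fournier} proved that bounded solutions are unique, and Guillen and Silvestre \cite{GS} ruled out blow-up.

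For large inhomogeneous data there are two kinds of uniqueness theorem. The first allows vacuum but needs several derivatives, such as weighted $H^4$ in Henderson, Snelson and Tarfulea \cite{HST19}. The second allows rough data but excludes vacuum. The same authors \cite{HST20} proved local existence for bounded decaying data, and uniqueness if the datum is also H\"older continuous and is bounded below, near every $x$, on some ball of velocities. Henderson and Wang \cite{HW} weakened the regularity required in $v$.

\medskip
\noindent$\bullet$ {\bf Non-uniqueness in kinetic theory}

Gismondi, Golding and Novack \cite{GGN} constructed rough stationary solutions of the isotropic Landau model. They conjectured that renormalized solutions of the inhomogeneous Landau and Boltzmann equations are not unique \cite[Section 1.2]{GGN}. For the hard-sphere Boltzmann equation this was proved in \cite{OA1,OA2}, the work closest to ours. Those papers place cold jets at geometrically shrinking scales and compare a dormant approximation with a seeded one. Their datum is unbounded; below a Maxwellian the hard-sphere equation has local uniqueness \cite{KS}. For non-uniqueness in Vlasov--Poisson systems see \cite{Iacobelli,VP}. We know of no earlier non-uniqueness result for \eqref{landau}.

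\medskip
\noindent$\bullet$ {\bf Instability in similarity variables}

In the approach of Jia and \v Sver\'ak \cite{JS}, Vishik \cite{Vishik} and Albritton, Bru\'e and Colombo \cite{ABC}, a scale-invariant background amplifies a disturbance that comes from $\log t=-\infty$ and leaves no trace in the datum. Chen, Dong and Zheng \cite{CDZ} showed that the equation need not be scale invariant. The two solutions survive additional terms that vanish in similarity variables like a suitable power of $t$. In their case these terms are a noise, an initial velocity and a change of the force.

\medskip
Our construction for \eqref{landau} has a similar feature. We choose anisotropic similarity variables that are not a symmetry of the equation. In them one entry of $A[f]$ is scale invariant, and the rest of the collision operator is a decaying perturbation. In place of an unstable eigenvalue we build a nonlinear amplifier with two states, which passes its state from each scale to the next larger one.

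Several ingredients have precedents. The comparison of seeded and unseeded approximations appears in \cite{OA1,OA2}, non-uniqueness by transfer from small to large scales in \cite{CP}, and the design of a cascade as a circuit in \cite{Tao}. A stochastic representation of \eqref{landau} is used in \cite{HST19}. Our scale-invariant equation is a relative of the model in \cite{IM}, and Lemma \ref{blinds} adapts the Venetian blind construction of geometric measure theory \cite{Falconer}.

\subsection{Main results}

\begin{definition}
A classical solution of \eqref{landau} on $[0,T]$ is a continuous function $f\geq 0$ on $[0,T]\times\T^3\times\R^3$ such that:
\\(1) $f(0)=f_0$, and $f\le Ke^{-\mu|v|^2}$ for some $K,\mu>0$;
\\(2) for $t>0$, $f$ is $C^\infty$ and satisfies the equation pointwise.
\end{definition}

Let $\Gamma$ be the circle $\{x\in\T^3:x_1=x_2=0\}$.

\begin{theorem}\label{thm1}
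Let $\nu\in(0,1)$ and $\varepsilon>0$. There is $f_0\ge0$, supported in $\{|v|\le2\}$, smooth outside $\Gamma\times\R^3$ and with $\|f_0\|_{C^\nu(\T^3\times\R^3)}\le\varepsilon$, for which \eqref{landau} has two classical solutions $f^+,f^-$ on some interval $[0,T]$. They do not coincide on any interval $[0,t]$, $0<t\le T$.
\end{theorem}

\begin{remark}
Classical solutions conserve mass, momentum and energy locally, and they satisfy the renormalized equation with no defect measure. After time $T$ they can be continued by the existence theory of \cite{Villani,AV}. So Theorem \ref{thm1} proves the Landau part of the conjecture in \cite{GGN} for the Coulomb interaction on the torus.
\end{remark}

Theorem \ref{thm1} is the case $h=0$ of the next result.

\begin{theorem}\label{thm2}
Let $h\ge0$ be smooth, and suppose that for some $\mu>0$
\begin{equation}\label{flat}
|\nabla_{x,v}^jh(x,v)|\le C_{j,k}\dist(x,\Gamma)^ke^{-\mu|v|^2}\qquad\text{for all }j,k\ge0 .
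\end{equation}
For all $\nu\in(0,1)$ and $\varepsilon>0$ there is $f_*\ge0$, supported in $\{|v|\le2\}$, smooth outside $\Gamma\times\R^3$ and with $\|f_*\|_{C^\nu}\le\varepsilon$, such that the conclusion of Theorem \ref{thm1} holds for $f_0=h+f_*$.
\end{theorem}

\begin{remark}
Taking $h\in C_c^\infty$ supported away from $\Gamma$, we see that data with two classical solutions are dense among nonnegative $L^p$ functions, $1\le p<\infty$. Taking $h>0$ off $\Gamma$, we see that one circle of vacuum destroys the uniqueness for H\"older data proved in \cite{HST20}. We do not decide the case of Lipschitz data.
\end{remark}

\subsection{Notations}

The letters $c,C$ denote absolute positive constants. We choose three large parameters in this order: an integer $R$, a number $\Omega$, and a first level $n_0$. We put
\[
N=R^{20},\qquad\Lambda=N^{16},\qquad\theta=\Omega^{-2},\qquad t_n=5^{-n},
\]
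and require $\Omega\ge N^{30}$. Constants $c_*,C_*$ may depend on $h,R,\Omega$, but not on $n_0$. The symbol $o(1)$ refers to $n_0\to\infty$ with $h,R,\Omega$ fixed, uniformly in all other variables.

A quantity is \emph{negligible} if it is $O(e^{-R^c})$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

We use two facts about a continuous martingale $\mathcal M$ starting from $0$; see \cite{RY}. The first is Bernstein's inequality
\begin{equation}\label{bern}
\Prob\Big(\sup_{s\le t}|\mathcal M_s|\ge r,\ \langle\mathcal M\rangle_t\le\kappa\Big)\le2e^{-r^2/(2\kappa)}.
\end{equation}
The second is the time change theorem: $\mathcal M_s={\rm B}(\langle\mathcal M\rangle_s)$, where ${\rm B}$ is a Brownian motion, on a possibly enlarged space, independent of the initial $\sigma$-field.

\subsection{Main steps and propositions}

\noindent{\bf Similarity variables.} The variables $(\tau,y,\xi,z,\zeta)$ of \emph{level} $n$, with $\zeta=(\zeta_2,\zeta_3)$, are defined by
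\[
t=5^{-n}\tau,\quad x_1=(5R)^{-n}y,\quad v_1=R^{-n}\xi,\quad x_2=(-5)^{-n}z,\quad (v_2,v_3)=((-1)^n\zeta_2,\zeta_3).
\]
We call $w=(z-\tau\zeta_2,\zeta_2,\zeta_3)$ the \emph{label}. It is constant under free transport. At level $n+1$ the same point has time $5\tau$ and label $w^+=(-5w_1,-w_2,w_3)$.

Write $f=(5/R)^nF$ and $D_n=2\cdot5^{-n}R^{2n}A_{11}[f]$. Then $D_n=(5/R^2)^{k-n}D_k$, and
\begin{equation}\label{Dn}
D_n=2\iint\frac{|\zeta-\zeta'|^2\,F(\xi',\zeta')}{\big(|\zeta-\zeta'|^2+R^{-2n}|\xi-\xi'|^2\big)^{3/2}}\dd\xi'\dd\zeta' .
\end{equation}
The kernel is at most $|\zeta-\zeta'|^{-1}$. Formally, for solutions independent of $x_3$, \eqref{landau} becomes
\[
\partial_\tau F+\xi\partial_yF+\zeta_2\partial_zF=\tfrac12D_n\partial_\xi^2F+O(R^{-n}).
\]
This only motivates the construction; all estimates are made on \eqref{landau} itself.

\medskip
\noindent{\bf Pulses.} The dependence of the datum on the label is used to make $D_n$ large at prescribed times. Put $r_i=2+iN^{-3}$ for $1\le i\le N$. The \emph{pulse times} $s$ and their strengths $\lambda_s$ are
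\[
\begin{array}{c|ccccc}
s&r_1,\dots,r_N&3-N^{-3}&3&4-N^{-3}&4\\\hline
\lambda_s&N^{-1}&N^{-12}&R^7N&N^{-12}&R^{17}N
\end{array}
\]
Each has a \emph{pulse window} $W_s=[s-\theta,s+\theta]$. We also put $W_1=[0.97,1.03]$, which is not a pulse window. Given a function $\Psi$ of the label, define
\[
\sigma(\tau,w)=\int_{\R^2}\frac{\Psi(w')}{|\zeta-\zeta'|}\dd\zeta',\qquad\text{where }w=(z-\tau\zeta_2,\zeta),\quad w'=(z-\tau\zeta_2',\zeta').
\]

\begin{proposition}\label{profile}
There are $\omega\in(0,\frac1{10})$ and a smooth $\Psi\ge0$, compactly supported in the box
\begin{equation}\label{box}
|w_1/\omega+\tfrac53|<\tfrac1{100},\qquad|w_2/\omega-1|<\tfrac1{100},\qquad|w_3|<\tfrac32,
\end{equation}
such that, with absolute constants:
\\{\bf(1)} $\sigma(\tau,w)\le C$ for all $w$, if $\tau$ is in no pulse window;
\\{\bf(2)} for each pulse, $\int_{W_s}\sup_w\sigma\dd\tau\le C\lambda_s$, and $\int_{W_s}\sigma(\tau,w)\dd\tau\ge c\lambda_s$ for $w\in\supp\Psi$;
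\\{\bf(3)} $\int_{5W_1}\sigma(\tau,w^+)\dd\tau\ge c$ for $w\in\supp\Psi$.
\end{proposition}

The proof is in the Appendix. The function $\sigma$ is uniformly continuous on bounded sets.

\medskip
\noindent{\bf Tubes.} A \emph{tube} $e$ consists of an affine function $\ell_e(\tau)$ and a profile $g_e(y,\xi)$. The line $y=\Omega\ell_e(\tau)$ is its \emph{axis}. Every level carries the following \emph{signal tubes}, with $1\le i,j\le N$.
\[
\begin{array}{c|cc|ccc|l}
e&s_e&d_e&\alpha_e&\beta_e&m_e&\text{feeders of }e\\\hline
\X&1&2&RN&1&R^{-1}N&\U\text{ of the next smaller scale}\\
\Y_{ij}&r_i&3&R^{-1}&R^{-1}&R^{-5}&\X\\
\Z_j&3&4&R^{-2}&RN&R^{-9}N&\Y_{1j},\dots,\Y_{Nj}\\
\U&4&5&N&R^3N&R^6N&\Z_1,\dots,\Z_N
\end{array}
\]
Set $\ell_\X\equiv\frac1{5R}$ and $\ell_\U\equiv1$. Thus $\X$ of level $n$ and its feeder, $\U$ of level $n+1$, have the same physical axis. With numbers $\eta_j\in(0,1)$ chosen below, the graph of $\ell_{\Y_{ij}}$ passes through $(r_i,\frac1{5R})$ and $(3,\eta_j)$, and that of $\ell_{\Z_j}$ through $(3,\eta_j)$ and $(4,1)$.

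For a signal tube put
\[
p=\frac{y+(s_e-\tau)\xi-\Omega\ell_e(s_e)}{\alpha_e},\qquad q=\frac{y+(d_e-\tau)\xi-\Omega\ell_e(d_e)}{\beta_e}.
\]
These are the normalized offsets of a free particle at times $s_e$ and $d_e$, and
\begin{equation}\label{interp}
(d_e-s_e)\big(y-\Omega\ell_e(\tau)\big)=(d_e-\tau)\alpha_ep+(\tau-s_e)\beta_eq .
\end{equation}
Fix smooth functions with $1_{[-2,2]}\le\psi\le1_{[-3,3]}$ and $1_{[4,R-1]}\le\phi\le1_{[3,R]}$, where $\psi$ does not depend on $R$. Define
\[
g_e=\frac{m_e}{\alpha_e\beta_e}\,\psi(p)\phi(q)\Big|_{\tau=0}.
\]
The tube \emph{receives} during $W_{s_e}$ and \emph{delivers} during $I_e$, where
\[
I_\X=\bigcup_iW_{r_i},\qquad I_{\Y_{ij}}=W_3,\qquad I_{\Z_j}=W_4,\qquad I_\U=5W_1 .
\]
Its lifetime is $T_e=\max I_e$.

Each tube $e$ of type $\Y$ or $\Z$ has a \emph{heater}. This is one more tube, whose affine function $\ell$ has slope $\ell'\in(0,1)$ and agrees with $\ell_e$ at $u=d_e-N^{-3}$. Its profile is
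\[
\psi\Big(\frac{y+u\xi-\Omega\ell(u)}\Lambda\Big)\,\psi\Big(\frac{\xi-\Omega\ell'}\Lambda\Big),
\]
and its lifetime is $u+\theta$. We call $W_u$ the heater window of $e$.

A level has at most $3N^2$ tubes. Every profile is at most $1$ and is supported in $\{\delta_e\le N^{17}\}$ at $\tau=0$, where
\[
\delta_e=|y-\Omega\ell_e(\tau)|+|\xi-\Omega\ell_e'| .
\]

Before choosing $\Omega$, we choose the $\eta_j$ and the heater slopes so that the following hold.
\\{\bf(G1)} At pulse times, axes of one level meet only as designed: $\X$ and $\Y_{i1},\dots,\Y_{iN}$ at $r_i$; $\Z_j$ and its feeders at $3$; $\U$ and its feeders at $4$; a tube and its heater at $u$.
\\{\bf(G2)} The physical axes of all tubes of all levels are distinct, except for the pairs $\X,\U$ noted above.

A generic choice works. Indeed, the coefficient of $\eta_j$ in $\ell_{\Y_{ij}}$, respectively $\ell_{\Z_j}$, is the affine function that equals $1$ at time $3$ and vanishes at $r_i$, respectively $4$. No two of these zeros differ by a factor $5^k$, $k\neq 0$. So each of the countably many unwanted coincidences of signal tubes excludes at most a hyperplane of $(\eta_j)$. The same then holds for the heater slopes.

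The design works as follows. Since $\phi$ vanishes near $0$, an undisturbed tube leaves its own axis empty when it delivers. The next tube passes through this gap and is undisturbed too. If instead the first tube has been diffused, its gap is partly filled, and it diffuses the next one. The tubes $\Y_{ij}$ multiply the mass that carries this information. The tubes $\Z_j$ and $\U$ collect it for the next scale. The heaters spread the velocities of a tube by a known amount just before it delivers, which allows pointwise density bounds during the strong pulses.

\medskip
\noindent{\bf The datum and its approximations.} In the variables of level $n$ at $\tau=0$, let
\begin{equation}\label{datum}
f_{n,e}=(5/R)^ng_e(y,\xi)\Psi(w),\qquad f_*=\sum_{n\ge n_0}\sum_ef_{n,e},
\end{equation}
extended periodically in $x$. For $M>n_0$, let $f_0^{M,-}$ be $h$ plus the levels $n_0\le n\le M$. Let $f_0^{M,+}$ be the same function, except that $\phi(q)$ is replaced by $\psi(3q/R)$ in the tube $\U$ of level $M$. We call this tube the \emph{seed}.

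The next proposition follows from the known theory for smooth data; see the Appendix.

\begin{proposition}\label{known}
There are $T,K>0$, depending only on $h$, with the following properties for all large $n_0$. Each $f_0^{M,\pm}$ has a classical solution $f=f^{M,\pm}\le Ke^{-\mu|v|^2/2}$ on $[0,T]$. On compact subsets of $\{t>0\}$ its derivatives are bounded uniformly in $M$. Moreover
\begin{equation}\label{FK}
\E f_0^{M,\pm}(x_t,v_t)\le f(t,x,v)\le e^{8\pi Kt}\,\E f_0^{M,\pm}(x_t,v_t),
\end{equation}
where $(x_s,v_s)\in\R^6$ starts from $(x,v)$ and solves
\[
{\rm d}x_s=-v_s\dd s,\qquad{\rm d}v_s=\sqrt{2A[f](t-s,x_s,v_s)}\dd{\rm B}_s .
\]
For bounded continuous $g$, the function $\E g(x_t,v_t)$ is continuous in $(t,x,v)$.
\end{proposition}

We call this process the \emph{path} from $(t,x,v)$. We place $(x_s,v_s)$ at time $t-s$, so a path runs backward and \emph{ends} at time $0$. In the variables of level $n$, $\xi$ is a martingale along the path. Its quadratic variation $\int D_n\dd\tau$ is called the \emph{heating}. The functions $p,q$ are also martingales, with
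\begin{equation}\label{QV}
\langle p\rangle=\alpha_e^{-2}\int(\tau-s_e)^2D_n\dd\tau,\qquad\langle q\rangle=\beta_e^{-2}\int(\tau-d_e)^2D_n\dd\tau .
\end{equation}
The solutions $f^{M,\pm}$ do not depend on $x_3$, and we omit that variable.

Fix $\bar w\in\supp\Psi$. Let $J_n[f]=\int_{W_1}D_n\dd\tau$, where $D_n$ is evaluated at $y=\Omega\ell_\X$, $\xi=0$, $w=\bar w$. The main proposition says that every level remembers the seed.

\begin{proposition}\label{main}
If $R$, $\Omega$ and $n_0$ are successively chosen large enough, then
\[
J_n[f^{M,+}]\ge c,\qquad J_n[f^{M,-}]\le C/R\qquad\text{for all }n_0\le n<M .
\]
\end{proposition}

\section{Proof of Proposition \ref{main}}

In this section $f$ is one of the solutions $f^{M,\pm}$. Subsection \ref{s1} shows that a tube is heated only by the tubes it was designed to meet. Subsection \ref{s2} gives upper bounds that hold with or without the seed. Subsection \ref{s3} propagates the two states.

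\subsection{Reduction to neighbouring tubes}\label{s1}

For a tube $e$ of level $n$, let $G_e(\tau,y,\xi,w)$ be the expectation of $g_e$ at the end of the path from that point. Put
\[
\rho_e(\tau,y,w)=\int_{|\xi-\Omega\ell_e'|\le N^{19}}G_e\dd\xi,\qquad
D_e(\tau,y,w)=2\int\frac{\Psi(w')\rho_e(\tau,y,w')}{|\zeta-\zeta'|}\dd\zeta' .
\]
So $D_e$ lies between $2\sigma\min\rho_e$ and $2\sigma\max\rho_e$, the extrema being over labels in $\supp\Psi$. The \emph{corridor} of $e$ is the set
\[
\tau\le T_e,\qquad\delta_e\le N^{20},\qquad\dist(w,\supp\Psi)\le t_n^{1/4}.
\]
A tube is always its own \emph{neighbour}. Tubes that meet as in (G1) are neighbours during that pulse window. The tube $\X$ and its feeder are neighbours while $\X$ receives. There are no other neighbours.

\begin{lemma}\label{reduction}
Let $\Omega$ and then $n_0$ be large, and let $e$ be a tube of level $n$.
\\(i) Consider the path from a point with $\tau\le T_e$ and $w\in\supp\Psi$. If $\delta_e\ge N^{19}$, then $G_e$ is negligible. Otherwise, w.o.p.\ the path stays in the corridor and its label changes by $o(1)$.
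\\(ii) There is a function $\mathcal E(\tau)$ with $\int_0^{T_e}\mathcal E\le e^{-N}$ such that, in the corridor,
\begin{equation}\label{sum}
\Big|D_n-\sum_{e'}(5/R^2)^{n'-n}D_{e'}\Big|\le\mathcal E(\tau).
\end{equation}
The sum is over the current neighbours $e'$ of $e$. The level of $e'$ is $n'$, and $D_{e'}$ is evaluated in the variables of that level.
\end{lemma}

\begin{proof}
Let $\mathcal Q_n=\{t\le6t_n,\ |x_1|\le t_n,\ |x_2|\le20\omega t_n\}$, and put
\[
\kappa=\max_{n_0\le n\le M}\int_0^6\sup D_n\dd\tau<\infty,\qquad S=N^{18}+R\sqrt\kappa .
\]
The supremum is over all $v$ and all $x$ with $(t,x)\in\mathcal Q_n$. The corridors of level $n$ lie over $\mathcal Q_n$.

\medskip
\noindent{\bf Step 1: the background and the larger scales.}
Call a path from a point over $\mathcal Q_n$ \emph{slow} if $\sup_s|v_s-v|\le t_n^{1/3}$. Since $|A[f]|\le C_*$, \eqref{bern} shows that a path fails to be slow with probability at most $6\exp(-c_*t_n^{-1/3})$.

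Insert \eqref{FK} into $A[f]$. Velocities $|v|\ge t_n^{-1/4}$ contribute less than any power of $t_n$, by the Gaussian bound. For the remaining velocities, so do the paths that are not slow. The slow paths then end in $\{|x_1|+|x_2|\le t_n^{1/2}\}$. There $h$ is smaller than any power of $t_n$ by \eqref{flat}, and no periodic copy of $f_*$ is present.

On the supports of the levels $k\le n-2$ we have $|x_2|\ge41\omega t_n$ and $|v_2|\le1.01\omega$, so no slow path ends there. Since $R^{2n}$ is a fixed power of $t_n^{-1}$, we obtain over $\mathcal Q_n$
\begin{equation}\label{decomp}
D_n=(1+o(1))\sum_{j\ge-1}\sum_{e'}D^{j,e'}+o(1).
\end{equation}
Here $D^{j,e'}$ is \eqref{Dn} computed for the function $\E[f_{n+j,e'}(x_t,v_t);\text{ slow}]$.

\medskip
\noindent{\bf Step 2: a rough bound.}
A slow path that ends in the support of $f_{n+j,e'}$ stays over $\mathcal Q_n$ if $j\ge0$, and over $\mathcal Q_{n-1}$ if $j=-1$. So its heating, in the variables of level $n$, is at most $R^2\kappa$.

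In these variables the axis of the tube is $y=\Omega\ell_{j,e'}(\tau)$, with $\ell_{j,e'}(\tau)=(5R)^{-j}\ell_{e'}(5^j\tau)$. Put $\delta=|y-\Omega\ell_{j,e'}(\tau)|+|\xi-\Omega\ell_{j,e'}'|$. Then $\delta\le N^{18}$ on the initial support. By \eqref{bern}, a path is slow and ends in that support with probability at most $Ce^{-c\delta^2/S^2}$, where $\delta$ is taken at the starting point. The probability is zero if $|\zeta|>2$.

Along a slow path the label of level $n+j$ changes by at most $C5^jt_n^{1/3}$. This is $o(1)$ for $j\le n/4$. Integration in \eqref{Dn} therefore gives
\begin{equation}\label{rough}
D^{j,e'}\le CS\,(5/R)^j(\sigma_j+o_j)\exp\big(-c|y-\Omega\ell_{j,e'}(\tau)|^2/S^2\big).
\end{equation}
Here $\sigma_j$ is $\sigma$ in the variables of level $n+j$, and $o_j=o(1)$ for $j\le n/4$, while $o_j=C\|\Psi\|_\infty$ for $j>n/4$. In particular $\sum_j(5/R)^jo_j=o(1)$.

Proposition \ref{profile} gives $\int_0^6\sup\sigma_j\dd\tau\le CN^2$. Summing \eqref{rough}, we get $\kappa\le CRN^4S\le N^{23}+RN^5\sqrt\kappa$. Hence
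\[
\kappa\le2N^{23},\qquad S\le2N^{18}.
\]
For (i), note that a slow path with starting label in $\supp\Psi$ stays over $\mathcal Q_n$ if it ends in $\supp g_e$ or starts with $\delta_e\le N^{19}$. Its heating is then at most $\kappa$, and \eqref{bern} proves both claims.

\medskip
\noindent{\bf Step 3: tubes that are not neighbours.}
By \eqref{box}, in the corridor we have $|z/\omega-\tau+\frac53|\le\frac{1+\tau}{100}$. Also $\sigma_j=0$ unless the same inequality holds in the variables of level $n+j$. This has two consequences in the corridor.

First, $\sigma_j\le C$ for $j\ne0$. For $j=-1$ no pulse has yet occurred. For $j\ge1$ the pulses have $5^j\tau\le4.1$. At such times the corridor has $z/\omega<-0.8$, whereas $\sigma_j=0$ for $|z/\omega|>0.5$.

Second, the inequalities for levels $k$ and $k+1$ are compatible only when the time of level $k$ is in $W_1$. So if $e,e'$ is a pair $\X,\U$ with a common axis, then $\sigma_j=0$ whenever they are not neighbours.

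Now let $e'$ have an axis different from that of $e$. As $\Omega\to\infty$, the supremum over the corridor of the exponential in \eqref{rough} tends to zero for all but at most one $\tau$. If $j=0$ and $\ell_{e'}(s)\ne\ell_e(s)$, it tends to zero uniformly on $W_s$. In that window we use $\int_{W_s}\sup\sigma\le C\lambda_s$. In all other cases we use $\sigma_j\le C$.

By (G1), (G2) and dominated convergence in $(\tau,j)$, the non-neighbours contribute at most $\frac14e^{-N}+o(1)$ to $\int\mathcal E$ once $\Omega$ is large. The bounds used here do not depend on $\Psi$, so this choice of $\Omega$ is not circular.

\medskip
\noindent{\bf Step 4: neighbours.}
Here $|j|\le1$, and we work in the variables of the neighbour. By Step 2, the velocities with $|\xi'-\Omega\ell_{e'}'|>N^{19}$ contribute at most $e^{-cN^2}\sigma_j+o(1)$. On the remaining bounded range, we may replace $\Psi$ at the end of the path by $\Psi(w')$, drop the restriction to slow paths, and replace the kernel in \eqref{Dn} by $|\zeta-\zeta'|^{-1}$. Each change costs $o(1)$, the last by dominated convergence. What remains is $(5/R^2)^jD_{e'}$. With \eqref{decomp} this proves (ii).
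\end{proof}

From now on all paths start with label in $\supp\Psi$. We call a path \emph{regular} if it stays in the corridor and its label changes by $o(1)$.

\subsection{Upper bounds on the densities}\label{s2}

Put $\hat\rho_e=\Lambda$ for a heater, and for a signal tube
\[
\hat\rho_e(\tau)=m_e\min\Big\{\frac1{\beta_e|\tau-s_e|},\ \frac R{\alpha_e|\tau-d_e|}\Big\}.
\]
From the table, for $\tau\in[0,6]$,
\begin{equation}\label{hats}
\begin{aligned}
&\hat\rho_\X\le CN/R,&&(\tau-2)^2\hat\rho_\X\le C/R,&&\hat\rho_\Y\le CR^{-3},\\
&\hat\rho_\Z\le CR^{-6}N,\quad&&(\tau-3)^2\hat\rho_\Z\le CR^{-10},\quad&&\hat\rho_\U\le CR^7 .
\end{aligned}
\end{equation}
Also $\hat\rho_e\ge N^{-1}$, and $\hat\rho_e\le2m_e/\beta_e$ on $I_e$. We use the bootstrap hypothesis
\begin{equation}\label{H}
\rho_e\le R^{1/4}\hat\rho_e(\tau)\quad\text{for all tubes of all levels, }\tau\le T_e,\ y\in\R,\ w\in\supp\Psi .
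\end{equation}
For types $\Y,\Z$ let $\tau_e$ be the left endpoint of the heater window. For types $\X,\U$ let $\tau_e=T_e$.

\begin{lemma}\label{budget}
Assume \eqref{H} up to the physical starting time of a regular path of a tube $e$.
\\(i) If $e$ is a signal tube, then on $[0,\tau_e]$ we have $\langle p\rangle\le R^{-1/2}$ and $\langle q\rangle\le CR^{5/4}$.
\\(ii) Suppose also that the path covers $W_{s_e}$, and that in this window, at the position of the path, every feeder $e'$ satisfies $\gamma_1\le\beta_{e'}\rho_{e'}/m_{e'}\le\gamma_2$ for all labels in $\supp\Psi$. Then on $[0,\tau_e]$
\begin{equation}\label{input}
c\gamma_1R-R^{-1/2}\le\langle q\rangle\le C\gamma_2R+R^{-1/2}.
\end{equation}
For $\X$ of level $M$, which has no feeder, this holds with $\gamma_1=\gamma_2=0$.
\\(iii) For types $\Y,\Z$, the heating is at most $N^5$ in the heater window and at most $N^3$ outside it. On $[\tau_e,T_e]$ we have $\langle q\rangle\le R^{-1/2}$.
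\\(iv) For a heater, the total heating is at most $N^{18}$.
\end{lemma}

\begin{proof}
We insert \eqref{sum} into \eqref{QV}. The contribution of $\mathcal E$ is negligible.

Consider first the feeders. In each case the number of feeders, times the strength of the window, times $m_{e'}/\beta_{e'}$, equals $R\beta_e^2$:
\begin{equation}\label{match}
\begin{aligned}
\X:&\ \ R^{-2}\cdot R^3=R,&\qquad\Y:&\ \ N^{-1}\cdot R^{-1}N=R^{-1},\\
\Z:&\ \ N\cdot R^7N\cdot R^{-4}=R^3N^2,&\U:&\ \ N\cdot R^{17}N\cdot R^{-10}=R^7N^2 .
\end{aligned}
\end{equation}
For $\X$ the strength $R^{-2}$ comes from the change of level, and we use parts (1) and (3) of Proposition \ref{profile}. For the others we use part (2). Along a regular path, $\sigma$ differs by $o(1)$ from its value at the starting label. So under the assumption of (ii), the feeders contribute between $c\gamma_1R$ and $C\gamma_2R$ to $\langle q\rangle$.

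The upper bound also holds on part of the window, and \eqref{H} allows $\gamma_2=2R^{1/4}$. The feeders contribute less than $N^{-1}$ to $\langle p\rangle$. For $\X$ this is because $\alpha_\X=RN$. For the others it is because $(\tau-s_e)^2\le\theta^2$.

Next consider the other neighbours on $[0,\tau_e]$. Outside $W_3\cup W_4$ we have $\int\sup\sigma\dd\tau\le C$. We use \eqref{hats} and omit a common factor $CR^{1/4}$.
\begin{itemize}
\item For $\X$, the neighbours are itself and, in each $W_{r_i}$, $N$ tubes of type $\Y$. In these windows $|\tau-2|\le2N^{-2}$. The contributions are at most $(N/R)/(RN)^2$ to $\langle p\rangle$ and $R^{-1}$ to $\langle q\rangle$.
\item For $\Y_{ij}$, the neighbours are itself and, in the one window $W_{r_i}$ of strength $N^{-1}$, the tubes $\Y_{ij'}$. The heating is at most $R^{-3}$, so both contributions are at most $R^{-1}$.
\item For $\Z_j$, only the tube itself remains. The contributions are at most $R^{-10}/R^{-4}$ to $\langle p\rangle$, since $W_3$ carries the factor $\theta^2$, and $R^7N\cdot R^{-6}N/(RN)^2=R^{-1}$ to $\langle q\rangle$.
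\item For $\U$, the neighbours are itself and the tube $\X$ that it feeds. The latter gives heating at most $R^2\cdot R^{-1}$. The contributions are at most $R^7N\cdot R^7/N^2=R^{-6}$ to $\langle p\rangle$, since $W_4$ carries the factor $\theta^2$, and $R^{17}N\cdot R^7/(R^3N)^2=R^{-2}$ to $\langle q\rangle$.
\end{itemize}
With the factor restored, all these contributions are $O(R^{-3/4})$. This proves (i) and (ii).

For (iii), part (i) bounds the heating on $[0,\tau_e]$ by $C(\alpha_e^2+R^{5/4}\beta_e^2)$. The heater window gives at most $CR^{1/4}\Lambda N^{-12}\le N^5$. The remaining times give at most $CR^{1/4}R^7N^2$, by \eqref{hats} and \eqref{match}. The first and third bounds are much smaller than $N^3$. On $[\tau_e,T_e]$ we have $|\tau-d_e|\le2N^{-3}$, so there $\langle q\rangle\le CR^2N^{-6}N^5$.

For (iv), the lifetime of a heater ends before $W_4$. Its only other neighbour is the tube it heats. So its heating is at most $CR^{1/4}R^7N\Lambda\le N^{18}$.
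\end{proof}

By Lemma \ref{budget} and \eqref{bern}, for a signal tube and a starting point with $\delta_e<N^{19}$, w.o.p.
\begin{equation}\label{moves}
\begin{gathered}
\text{on $[0,\tau_e]$, $p$ varies by at most $\tfrac12$ and $q$ by at most $R/10$;}\\
\text{on $[\tau_e,T_e]$, $q$ varies by at most $\tfrac12$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{upper}
The bound \eqref{H} holds at all times, with $C$ in place of $R^{1/4}$.
\end{lemma}

\begin{proof}
It suffices to prove the improved bound up to any physical time up to which \eqref{H} holds; at time $0$ no hypothesis is needed. Indeed, there are finitely many tubes, each $\rho_e$ is continuous, and by Lemma \ref{reduction}(i) it is negligible outside a compact range of $y$. Negligible errors in $G_e$ remain negligible in $\rho_e$.

\medskip
\noindent{\bf Step 1: signal tubes with $\tau\le\tau_e$.} By \eqref{moves}, up to a negligible error,
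\begin{equation}\label{Gbox}
G_e\le\frac{m_e}{\alpha_e\beta_e}1_{\{|p|\le4,\ |q|\le2R\}} .
\end{equation}
This also holds for the seed. Since $|\partial_\xi p|=|\tau-s_e|/\alpha_e$ and $|\partial_\xi q|=|\tau-d_e|/\beta_e$, we get $\rho_e\le C\hat\rho_e$.

\medskip
\noindent{\bf Step 2: heaters.} By Lemma \ref{budget}(iv), w.o.p.\ $\xi$ varies by at most $N^{10}=N^{-6}\Lambda$. So $G_e$ differs by $O(N^{-6})$ from the freely transported profile, and it is negligible for $|\xi-\Omega\ell_e'|\ge4\Lambda$. Hence $\rho_e\le C\Lambda$. In the heater window we obtain more precisely
\begin{equation}\label{heater}
\rho_e=\Lambda\Big(\int\psi+O(N^{-6})\Big)\qquad\text{if }|y-\Omega\ell_e(\tau)|\le\Lambda .
\end{equation}

\medskip
\noindent{\bf Step 3: types $\Y,\Z$ with $\tau\ge\tau_e$.} The profile is supported in $\{\delta_e\le N^3\}$. By Lemma \ref{budget}(iii), w.o.p.\ $\xi$ varies by at most $N^3$. Therefore
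\begin{equation}\label{far}
G_e\text{ is negligible unless }\delta_e\le N^4 .
\end{equation}
If $\delta_e\le N^4$, then w.o.p.\ the path spends the heater window in the region where \eqref{heater} applies to the heater of $e$.

Let $\tau'=\min\{\tau,\tau_e+2\theta\}$ and $P=\alpha_ep$. By \eqref{sum} and \eqref{heater}, w.o.p.\ the quadratic variation of $P$ on $[\tau_e,\tau']$ is $H+O(N^{-2})$, where
\[
H=2\Lambda\Big(\int\psi\Big)\int_{\tau_e}^{\tau'}(s-s_e)^2\sigma(s,w)\dd s\le CN^4 .
\]
The number $H$ is deterministic and does not depend on $y,\xi$. If $\tau'=\tau_e+2\theta$, then $H\ge cN^4$. The time change theorem gives, w.o.p.,
\begin{equation}\label{gauss}
P(\tau_e)=P(\tau')+\mathcal N+O(N^{-1/2}),
\end{equation}
where $\mathcal N$ is a centred Gaussian of variance $H$, independent of $P(\tau')$. Note that $N^{-1/2}\le R^{-8}\alpha_e$. By \eqref{moves}, up to a negligible error,
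\[
G_e\le\frac{m_e}{\alpha_e\beta_e}\,\Prob\big(|P(\tau')+\mathcal N|\le4\alpha_e\big).
\]
If $\tau'=\tau$, the integral of this probability over the starting value $P(\tau)$ is $8\alpha_e$. If $\tau'<\tau$, then w.o.p.\ $|P(\tau')-P(\tau)|\le N^2$, by Lemma \ref{budget}(iii). The probability is then at most $C\alpha_eN^{-2}\exp(-cP(\tau)^2/N^4)$ plus a negligible error. Since $|\partial_\xi P|\ge\frac12$, in both cases $\rho_e\le Cm_e/\beta_e\le C\hat\rho_e$.
\end{proof}

In particular, Lemma \ref{budget} and \eqref{moves}--\eqref{gauss} now hold unconditionally.

\subsection{Propagation of the two states}\label{s3}

The \emph{gap} of a signal tube is the set
\[
\tau\in I_e,\qquad|y-\Omega\ell_e(\tau)|\le\beta_e/2,\qquad w\in\supp\Psi .
\]
The tube is \emph{lit} if $\rho_e\ge R^{-1}m_e/\beta_e$ throughout its gap. It is \emph{dark} if $\rho_e\le R^{-2}m_e/\beta_e$ throughout its gap.

\begin{lemma}\label{gate}
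(i) A signal tube other than the seed is dark if all its feeders are dark, or if it has none.
\\(ii) A signal tube other than the seed is lit if it has feeders and all of them are lit.
\\(iii) The seed is lit.
\end{lemma}

\begin{proof}
We begin with two consequences of \eqref{interp}.

\smallskip
(a) Take a point over the gap with $|p|\le4$ (types $\X,\U$) or $\delta_e\le N^4$ (types $\Y,\Z$). Then $|q|\le1$. For $\X$ use $|\tau-2|\le2N^{-2}$. For $\U$ use $\tau-4\ge0.85$ and $\alpha_\U=R^{-3}\beta_\U$. For $\Y,\Z$ use $|\tau-d_e|\le\theta$.

\smallskip
(b) If $\tau\in W_{s_e}$, $|p|\le4$ and $|q|\le R$, then $(\tau,y)$ lies in the gap of every feeder $e'$. Indeed $|y-\Omega\ell_e(\tau)|\le6\alpha_e$. For types $\Y,\Z,\U$ we have $\alpha_e=\beta_{e'}/R$, and the two axes are $O(\Omega\theta)=O(\Omega^{-1})$ apart. For $\X$ the axes agree, and the change of level multiplies lengths by $5R$, with $5R\alpha_\X=5\beta_\U/R$.

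\smallskip
Consider a path starting at time $\tau$ over the gap, and put $\tau_1=\min\{\tau,\tau_e\}$.

\medskip
\noindent{\bf Proof of (i).} By \eqref{Gbox} and \eqref{far}, $G_e$ is negligible unless the starting point is as in (a). For such a point \eqref{moves} gives, w.o.p., $|q(\tau_1)|\le2$ and $|q|\le R$ on $[0,\tau_1]$.

If the path ends where $g_e\ne0$, then $|p(0)|\le3$ and $q(0)\ge3$. Outside a negligible event, such a path has $|p|\le4$ on $[0,\tau_1]$. By (b) it passes through the gaps of the feeders, so \eqref{input} with $\gamma_2=R^{-2}$ gives $\langle q\rangle\le2R^{-1/2}$ on $[0,\tau_1]$. But $q$ has moved by at least $1$ there. By \eqref{bern} this has negligible probability. So $\rho_e$ is negligible in the gap, and $e$ is dark.

\medskip
\noindent{\bf Proof of (ii).} Fix a point of the gap. Let $\Xi$ be the set of $\xi$ with $|p|\le1$ (types $\X,\U$) or $|\alpha_ep|\le N^2$ (types $\Y,\Z$). These points satisfy (a) and lie in the range of integration of $\rho_e$.

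Let $E_1=\{|p(\tau_1)|\le1\}$. For types $\X,\U$ this event is certain. For types $\Y,\Z$ we have $|P(\tau')|\le2N^2$ w.o.p.\ and $cN^4\le H\le CN^4$, so \eqref{gauss} gives $\Prob(E_1)\ge c\alpha_eN^{-2}$. In all cases
\begin{equation}\label{E1}
\int_\Xi\Prob(E_1)\dd\xi\ge c\alpha_e .
\end{equation}
On $E_1$, outside a negligible event, we have $|q(\tau_1)|\le2$, and $|p|\le2$, $|q|\le R$ on $[0,\tau_1]$. By (b) and Lemma \ref{upper}, we may apply \eqref{input} with $\gamma_1=R^{-1}$ and $\gamma_2=C$. So the quadratic variation of $q$ on $[0,\tau_1]$ lies in $[c_0,C_0R]$, with absolute constants $c_0,C_0$.

Write $q(0)-q(\tau_1)={\rm B}(\langle q\rangle)$. The Brownian motion ${\rm B}$ is independent of the part of the path on $[\tau_1,\tau]$, hence of $E_1$. Let
\[
E_2=\big\{7\le{\rm B}(u)\le R/2\ \text{ for all }u\in[c_0,C_0R]\big\}.
\]
By the Markov property at $c_0$ and the reflection principle,
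\[
\Prob(E_2)\ge\Prob\big({\rm B}(c_0)\ge8\big)\,\Prob\Big(\min_{[0,C_0R]}{\rm B}\ge-1\Big)-2e^{-R/(8C_0)}\ge cR^{-1/2}.
\]
On $E_1\cap E_2$, outside a negligible event, $|p(0)|\le2$ and $5\le q(0)\le R/2+2$. There $g_e=m_e/(\alpha_e\beta_e)$. Independence and \eqref{E1} give, for large $R$,
\[
\rho_e\ge cR^{-1/2}m_e/\beta_e\ge R^{-1}m_e/\beta_e .
\]

\medskip
\noindent{\bf Proof of (iii).} Start over the gap with $|p|\le1$. By (a) and \eqref{moves}, w.o.p.\ the path ends where $\psi(p)\psi(3q/R)=1$. Hence $\rho_e\ge cm_e/\beta_e$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{main}}]
Apply Lemma \ref{gate} in the order $\X,\Y,\Z,\U$ within a level, and from each level to the one with the next smaller index. For $f^{M,-}$, the tube $\X$ of level $M$ has no feeder, so every signal tube is dark. For $f^{M,+}$, the seed is lit, so every signal tube of every level $n<M$ is lit.

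Let $n<M$. The line that defines $J_n$ lies in the corridor of $\X$ and, during $W_1$, in the spatial range of the gap of its feeder. We use \eqref{sum}. The tube $\X$ contributes between $0$ and $C/R$, by Lemma \ref{upper} and \eqref{hats}. By \eqref{match} and Proposition \ref{profile}, the feeder contributes at least $c$ if it is lit, and at most $C/R$ if it is dark. The error is at most $e^{-N}$.
\end{proof}

\section{Proof of the Main Theorems}

It suffices to prove Theorem \ref{thm2}. Choose $R$ so large that Proposition \ref{main} applies, that $C/R<c$ in its conclusion, and that $R^{1-\nu}>5^{1+\nu}$. Then fix the axes, $\Omega$ and $\Psi$.

\subsection{Regularity of the datum}

By \eqref{datum},
\[
\|f_{n,e}\|_\infty\le C_*(5/R)^n,\qquad\|\nabla_{x,v}f_{n,e}\|_\infty\le C_*25^n .
\]
Interpolation gives
\[
\|f_{n,e}\|_{C^\nu}\le C_*\big(5^{1+\nu}R^{\nu-1}\big)^n ,
\]
which is summable. The seed obeys the same bounds with $n=M$.

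Fix $n_0$ so large that Propositions \ref{known} and \ref{main} apply, that $\|f_*\|_{C^\nu}\le\varepsilon$, and that $f_*$ is supported in $\{|v|\le2\}$. The spatial supports of the levels shrink to $\Gamma$, so $f_*$ is smooth outside $\Gamma\times\R^3$. As $M\to\infty$, both $f_0^{M,+}$ and $f_0^{M,-}$ converge in $C^\nu$ to the same function $f_0=h+f_*$.

\subsection{Passage to the limit}

By Proposition \ref{known}, along a subsequence $f^{M,\pm}$ converges with all derivatives, locally uniformly in $\{t>0\}$, to a function $f^\pm$ with $0\le f^\pm\le Ke^{-\mu|v|^2/2}$. The Gaussian bound gives $A[f^{M,\pm}]\to A[f^\pm]$ locally uniformly. So $f^\pm$ satisfies the equation for $t>0$.

By \eqref{FK}, the boundedness of $A$ and the uniform $C^\nu$ bound on the data,
\[
|f^{M,\pm}(t,x,v)-f_0^{M,\pm}(x,v)|\le C_*\big(t|v|+\sqrt t\big)^\nu .
\]
This passes to the limit. Hence $f^+$ and $f^-$ are classical solutions with datum $f_0$.

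Finally, $J_n$ involves only the compact time interval $5^{-n}W_1\subset(0,T)$. So Proposition \ref{main} gives
\[
J_n[f^-]\le C/R<c\le J_n[f^+]\qquad\text{for every }n\ge n_0 .
\]
The two solutions therefore differ on each interval $5^{-n}W_1$. This proves Theorems \ref{thm1} and \ref{thm2}.\qed

\section{Appendix}

\subsection{Proof of Proposition \ref{profile}}

For a function $\Phi(a,b)$ on $\R^2$ put $\mathcal P\Phi(\tau,x)=\int\Phi(x-\tau b,b)\dd b$. Let $Q$ be the open square $|a+\frac53|<\frac1{100}$, $|b-1|<\frac1{100}$.

\begin{lemma}\label{blinds}
Take finitely many disjoint intervals $W_s=[s-\theta,s+\theta]$ and numbers $\lambda_s\ge4\theta$. There is $0\le\Phi\in C_c^\infty(Q)$ with $\iint\Phi\ge10^{-3}$ such that $\mathcal P\Phi\le1$ for $\tau\notin\bigcup W_s$, and for every $s$
\[
\int_{W_s}\sup_x\mathcal P\Phi\dd\tau\le3\lambda_s,\qquad\int_{W_s}\mathcal P\Phi(\tau,a+\tau b)\dd\tau\ge\lambda_s\quad\text{for }(a,b)\in\supp\Phi .
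\]
\end{lemma}

\begin{proof}
A change of variables gives
\begin{equation}\label{kernel}
\int_{W_s}\mathcal P\Phi(\tau,a+\tau b)\dd\tau=(\mathcal K_s*\Phi)(a,b),\qquad\mathcal K_s(a,b)=|b|^{-1}1_{\{|a+sb|\le\theta|b|\}},
\end{equation}
and $\mathcal K_s$ is locally integrable. We first construct $\Phi=\varrho1_\Sigma$, where $\varrho>0$ and $\Sigma\subset Q$ is a finite union of closed parallelograms, so that every inequality holds with a positive margin. We add the intervals one at a time. With no interval, take $\varrho=50$ and a square of side $\frac1{100}$.

Suppose that $\Phi=\varrho1_\Sigma$ has been constructed with $k$ parallelograms, and add $W_s$. Use the coordinates $u=a+sb$ and $b$. Tile the plane by the cells $u\in[id,(i+1)d]$, $b\in[jd,(j+1)d]$. From each cell contained in $\Sigma$ keep only the slat $u\in[id,id+l]$, where
\[
\varrho d\log(d/l)=\tfrac98\lambda_s .
\]
Let $\Phi'$ equal $\varrho d/l$ on the slats and $0$ elsewhere. We check that $\Phi'$ works for small $d$.

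On the line $a+\tau b=x$ we have $u=x-(\tau-s)b$. So the function $(d/l)1_{\{u\in d\mathbb Z+[0,l]\}}$ has mean $1$ and period $d/|\tau-s|$ in $b$. The line meets $\Sigma$ in at most $k$ intervals. Let $\Sigma_d$ be obtained by moving the sides of each parallelogram inward by the diameter of a cell. Then
\begin{equation}\label{disc}
\mathcal P(\varrho1_{\Sigma_d})-\frac{k\varrho d}{|\tau-s|}\le\mathcal P\Phi'\le\mathcal P\Phi+\frac{k\varrho d}{|\tau-s|}.
\end{equation}
Outside $W_s$ the errors are at most $k\varrho d/\theta$. Also $|\Sigma\setminus\Sigma_d|\to0$ as $d\to0$, and $\supp\Phi'\subset\Sigma$. By \eqref{kernel} and \eqref{disc}, all the earlier inequalities persist.

If $|\tau-s|\le d$, then inside $Q$ the line meets at most one strip $u\in[id,id+l]$. So $\mathcal P\Phi'\le(\varrho d/l)\min\{1,l/|\tau-s|\}$. For $d\le|\tau-s|\le\theta$ we use \eqref{disc} and $\mathcal P\Phi\le1$. Thus
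\[
\int_{W_s}\sup_x\mathcal P\Phi'\dd\tau\le2\varrho d\Big(1+\log\frac dl\Big)+2\theta+2k\varrho d\log\frac\theta d\ \longrightarrow\ \tfrac94\lambda_s+2\theta<3\lambda_s .
\]
If $(a,b)$ lies in a slat, that slat extends at least $d/2$ from $b$ on one side. Its part with $l/\theta\le|b-b'|\le d/2$ gives
\[
(\mathcal K_s*\Phi')(a,b)\ge\varrho d\log\frac{\theta d}{2l}\ \longrightarrow\ \tfrac98\lambda_s .
\]
This completes the induction.

Finally, mollify at a small scale. The mass and the upper bounds are preserved. The lower bounds persist on the slightly larger support, because each $\mathcal K_s*\Phi$ is continuous.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{profile}}]
Take $\Phi$ from Lemma \ref{blinds} for the pulses. For small $\omega$, let $L=\log(1/\omega)$ and let $\chi$ be smooth with $1_{[-1,1]}\le\chi\le1_{[-1-\omega,1+\omega]}$. Put
\[
\Psi(w)=\frac1{\omega L}\,\Phi\Big(\frac{w_1}\omega,\frac{w_2}\omega\Big)\chi(w_3).
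\]
For $w=(\omega a,\omega b,w_3)$ we have
\[
\sigma(\tau,w)=\int\Phi\big(a+\tau(b-b'),b'\big)\,k(b-b')\dd b',\qquad k(u)=\frac1L\int\frac{\chi(w_3-r)\dd r}{\sqrt{\omega^2u^2+r^2}} .
\]
For small $\omega$,
\[
k(u)\le\frac2L\log\Big(1+\frac4{\omega|u|}\Big)\le3+\frac2L\log_+\frac1{|u|}.
\]
If $w_3\in\supp\chi$ and $|u|\le3$, then $k(u)\ge L^{-1}\int_\omega^1(r+3\omega)^{-1}\dd r\ge\frac12$. Choose $\omega$ so that also $L\ge4\|\Phi\|_\infty$. Then
\[
\tfrac12\mathcal P\Phi(\tau,a+\tau b)\le\sigma(\tau,w)\le3\mathcal P\Phi(\tau,a+\tau b)+1 .
\]
The upper bound holds for all $w$, and the lower bound for $|b|\le\frac32$, $w_3\in\supp\chi$. Parts (1) and (2) follow from Lemma \ref{blinds}.

For (3), the label $w^+$ corresponds to $(-5a,-b)$. If $(a,b),(a',b')\in Q$, the lines $-5a-\tau b$ and $a'+\tau b'$ meet at $\tau=-(5a+a')/(b+b')\in5W_1$. Hence
\[
\int_{5W_1}\sigma(\tau,w^+)\dd\tau\ge\frac12\iint\frac{\Phi(a',b')}{b+b'}\dd a'\dd b'\ge10^{-4}.\qedhere
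\]
\end{proof}

\subsection{Proof of Proposition \ref{known}}

We use the following special cases of published results. Suppose that the datum is smooth and nonnegative, that all its derivatives are $O(e^{-\mu|v|^2})$, and that it is at least $\delta>0$ on a ball $\mathcal B\subset\T^3\times\R^3$.
\begin{itemize}
\item[(F1)] There is a unique local solution $f\ge0$ that is continuous in time with values in a Gaussian-weighted $H^4$ space \cite{HST19}.
\item[(F2)] This solution can be continued as long as a bound $f\le K'e^{-\mu'|v|^2}$ holds. If the bound holds on $[0,T]$, then on $[t_0,T]$, $t_0>0$, the density $\int f\dd v$ has a positive lower bound depending only on $K',\mu',\delta,\mathcal B,t_0,T$ \cite{HST19}.
\item[(F3)] A solution with such a Gaussian upper bound and such a lower bound on its density is smooth. At later times its derivatives are locally bounded in terms of these two bounds \cite{HS}.
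\end{itemize}

For large $n_0$ we have $f_0^{M,\pm}\le K_0e^{-\mu|v|^2}$, with $K_0$ depending only on $h$. Level $n_0$ supplies $\delta$ and $\mathcal B$ independent of $M$. Let $f$ be the local solution. By uniqueness in (F1), it does not depend on $x_3$.

The matrix $A[f]$ is bounded, and for $t>0$ it is smooth and positive definite. So the stochastic equation has a unique solution for $s<t$, which depends continuously in probability on $(t,x,v)$. Boundedness of $A[f]$ extends both properties to $s=t$. It\^o's formula gives
\[
f(t,x,v)=\E\Big[\exp\Big(8\pi\int_0^tf(t-s,x_s,v_s)\dd s\Big)f_0^{M,\pm}(x_t,v_t)\Big].
\]

Put $K=4K_0$ and $K_1=\sup_v(1+|v|)^4Ke^{-\mu|v|^2/2}$. As long as $(1+|v|)^4f\le2K_1$, both $f$ and $A[f]$ are bounded by $CK_1$. For $t\le T(K_0,\mu)$, the exponential above is then at most $2$, and $\E e^{\mu|v_t-v|^2}\le2$ by \eqref{bern}. Since $|v_t|^2\ge\frac12|v|^2-|v_t-v|^2$, we obtain $f\le Ke^{-\mu|v|^2/2}$, which improves the assumed bound.

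By continuity and (F2), the solution exists on $[0,T]$ with this bound, and \eqref{FK} follows. The uniform bounds on derivatives follow from (F2) and (F3).\qed

\end{document}
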